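# Noise-induced chaos and the Lyapunov spectrum of stochastic wave equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the wave equation $\partial_t^2w+2\alpha\partial_tw=\partial_x^2w+b(w)+\lambda\sigma(w)\xi$ on $[0,L]$ with Dirichlet boundary conditions, where $\xi$ is space-time white noise. Under a non-degeneracy condition on $\sigma$, we prove that the linearized dynamics expands $k$-dimensional volumes at the almost-sure exponential rate
$$\Big(\frac{\lambda^2\kappa}{8\pi^2}+o(1)\Big)(\log k)^2-\alpha k\qquad(k\to\infty),$$
where $\kappa$ is the time average of $\int_0^L|\sigma'(w)|^2\,\mathrm dx$. Thus the undamped equation has infinitely many unstable directions at every noise level. If $b$ is bounded and $\sigma$ is periodic, non-constant and nowhere zero, then the weakly damped equation is chaotic, and its Lyapunov dimension is asymptotic to $K\alpha^{-1}\log^2(1/\alpha)$ for an explicit $K$. By contrast, solutions of the driftless stochastic heat equation synchronize at every noise level.

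## 1. Introduction

This paper measures how strongly multiplicative noise excites a typical trajectory of a wave equation. A good example to keep in mind is the sine-Gordon equation
$$\partial_t^2w+2\alpha\,\partial_tw=\partial_x^2w-\sin w+\lambda\,(\xi_1\sin w+\xi_2),\tag{1.1}$$
where $\xi_1,\xi_2$ are independent space-time white noises. It describes a chain of damped pendulums under fluctuating gravity and thermal forcing. On a bounded interval with Dirichlet boundary conditions, its solution stays bounded in mean square when $\alpha>0$. We ask whether nearby solutions separate exponentially fast, and in how many directions.

Khoshnevisan and Kim [14] measured noise excitation by the second moment of the solution. As $\lambda\to\infty$, they found growth of order $\exp(c\lambda^4)$ for heat equations on an interval, and only $\exp(c\lambda)$ for wave equations on the line. Foondun and Joseph [11] completed the Dirichlet case. Much more is now known about the moments of stochastic waves; see Dalang and Mueller [8], Conus et al. [7], Balan and Song [3], and Balan, Chen and Wang [2].

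Moments are governed by rare events, and a typical trajectory of the heat equation is not excited at all. Indeed, let $u\ge\tilde u$ solve $\partial_tu=\partial_x^2u+\lambda\sigma(u)\xi$ with Dirichlet boundary conditions. Then
$$\mathrm e^{\pi^2t/L^2}\int_0^L(u_t-\tilde u_t)(x)\sin(\pi x/L)\,\mathrm dx$$
is a non-negative martingale. By the comparison principle [10], any two solutions therefore approach each other exponentially fast, whatever $\lambda$ is. See Khoshnevisan et al. [15] for decay rates on the circle. We will see that the wave equation behaves in the opposite way.

Fix $L,\lambda>0$ and $\alpha\in[0,1]$, and consider
$$\left[\begin{aligned}&\partial_t^2w_t(x)+2\alpha\,\partial_tw_t(x)=\partial_x^2w_t(x)+b(w_t(x))+\lambda\sigma(w_t(x))\cdot\xi,\\&w_t(0)=w_t(L)=0.\end{aligned}\right.\tag{1.2}$$
Here $\xi$ is a vector of $d\ge1$ independent space-time white noises with respect to a filtration $(\mathscr F_t)$. The functions $b:\mathbf R\to\mathbf R$ and $\sigma:\mathbf R\to\mathbf R^d$ are $C^1$ with bounded derivatives. For every initial state in $\mathscr H:=L^2\times H^{-1}$ there is a unique mild solution, and $(w,\partial_tw)$ is continuous in $\mathscr H$ [9, 19]. The derivative of $w$ with respect to its initial state, in a given direction, solves
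$$\partial_t^2v+2\alpha\,\partial_tv=\partial_x^2v+b'(w)v+\lambda v\,\sigma'(w)\cdot\xi.\tag{1.3}$$

A *$k$-frame* is a family of $k$ linearly independent, non-random elements of $\mathscr H$. Solve (1.3) from each of them, and let $V_k(t)$ be the volume in $\mathscr H$ of the parallelepiped that the solutions span at time $t$. The growth rate of $V_k$ plays the role of the sum of the first $k$ Lyapunov exponents.

We assume one of the following conditions.

- **(A)** $\inf|\sigma'|>0$.
- **(B)** $\sigma$ is periodic, non-constant and nowhere zero, and $b$ is bounded.

Condition (A) covers the hyperbolic Anderson model $\sigma(z)=z$, and (B) covers (1.1).

**Theorem 1.1.** *Assume (A) or (B). There are finite constants $\varepsilon_k\to0$, depending only on $(k,L,\lambda,b,\sigma)$, such that for every $\alpha\in[0,1]$, every initial state, every $k\ge2$ and every $k$-frame,*
$$\limsup_{t\to\infty}\frac1t\left|\log V_k(t)+\alpha kt-\frac{\lambda^2(\log k)^2}{8\pi^2}\int_0^t\!\!\int_0^L|\sigma'(w_s(x))|^2\,\mathrm dx\,\mathrm ds\right|\le\varepsilon_k(\log k)^2\quad\text{a.s.}\tag{1.4}$$

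Let $[\underline\Lambda_k,\overline\Lambda_k]$ be the smallest non-random closed interval that, for every initial state and every $k$-frame, a.s. contains all limit points of $t^{-1}\log V_k(t)$. Write $\langle\chi\rangle$ for the mean of a periodic function $\chi$.

**Theorem 1.2.** *Assume (B), or that $|\sigma'|$ is a positive constant. Let $\Lambda_k$ denote either $\underline\Lambda_k$ or $\overline\Lambda_k$, and set*
$$K:=\frac{\lambda^2L\,\langle|\sigma'|^2\rangle}{8\pi^2}.$$

1. *$\Lambda_k+\alpha k=(K+o(1))(\log k)^2$ as $k\to\infty$ and $\alpha\to0$, with no relation between the two. The value $\alpha=0$ is allowed.*
2. *As $\alpha\downarrow0$,*
$$\sup_k\Lambda_k\sim K\log^2(1/\alpha),\qquad\max\{k:\Lambda_k\ge0\}\sim\frac K\alpha\log^2(1/\alpha).$$
3. *Let $\delta\in(0,1)$ and let $\alpha>0$ be small enough. On the span of any frame of at least $1/\alpha$ vectors, the solution map of (1.3) a.s. has at least $\alpha^{-1+\delta}$ exponentially growing singular values. If $\alpha=0$, the number of such singular values tends to infinity with the size of the frame.*

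The two quantities in part 2 are the volume-growth versions of the sum of the positive Lyapunov exponents and of the Lyapunov, or Kaplan–Yorke, dimension. For (1.1) we have $K=\lambda^2L/(16\pi^2)$. Our statements concern volumes and fixed $\lambda$. We do not construct a stochastic flow or an attractor, and we do not claim that $\underline\Lambda_k=\overline\Lambda_k$.

In finite dimensions, positivity of the top exponent goes back to Furstenberg [12]. See Arnold et al. [1] for the random oscillator, and Newman [17] for exact spectra of isotropic matrix products. Bedrossian et al. [5] and Bedrossian and Punshon-Smith [6] proved positivity for weakly damped non-linear systems, including Galerkin truncations of the Navier–Stokes equations. Lian et al. [16] recently obtained a positive top exponent for the full two-dimensional stochastic Navier–Stokes equations with specially constructed forces. For deterministic damped waves in one dimension, Ilyin, Kostianko and Zelik [13] bound the attractor dimension by order $\alpha^{-1}\log(1/\alpha)$. We know of no earlier matching upper and lower asymptotics for the Lyapunov dimension of a chaotic stochastic PDE.

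Our starting point is the classical trace formula for volumes; see Baxendale [4], and Temam [18] for its use in dimension bounds. Here the formula expresses the growth rate as a product $HF$. The factor $F$ measures how much of the moving $k$-plane feels the noise, and $H$ measures how much of the resulting push leaves that plane. In a suitable norm $H+F\approx\pi^{-1}\log k$, and the upper bound follows.

The lower bound is harder, because either factor might be small. We use the fact that equivalent norms give the same growth rate. We weight each frequency band by a very large or a very small number, according to a coin toss. After averaging over the tosses, the product has the optimal size for *every* $k$-plane. This device appears to be new. It requires no information about stationary laws.

## 2. Proof of Theorem 1.1

Replacing $w_t(x)$ by $w_{ct}(cx)$, with $c=L/\pi$, changes $(\alpha,b,\lambda)$ to $(c\alpha,c^2b,c\lambda)$ and preserves the form of (1.4). So we assume that $L=\pi$ and that $\alpha$ lies in a fixed bounded interval.

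If $v$ solves (1.3), then $\mathrm e^{\alpha t}v$ solves
$$\partial_t^2v=\partial_x^2v+\beta v+v\,a\cdot\xi,\qquad\beta:=b'(w)+\alpha^2,\quad a:=\lambda\sigma'(w).\tag{2.1}$$
This substitution multiplies $V_k(t)$ by $\mathrm e^{\alpha kt}$ and by a factor that stays bounded away from $0$ and $\infty$. From now on we work with (2.1). We use only that $\beta$ and $a$ are bounded and predictable, together with the following fact.

**Lemma 2.1.** *For every $\delta\in(0,1)$ there is $c_\delta>0$, independent of $\alpha$ and of the initial state, such that $\mathrm E(|a_t(x)|^2\mid\mathscr F_{t-1})\ge c_\delta$ for a.e. $t\ge1$ and $x\in[\delta,\pi-\delta]$.*

*Proof.* This is clear under (A). Assume (B). For time lags $r\le\delta$, the Green function of the damped wave operator at $x$ does not feel the boundary. It equals
$$\tfrac12\mathrm e^{-\alpha r}I_0\big(\alpha\sqrt{r^2-(x-y)^2}\big)\mathbf 1_{\{|x-y|<r\}},$$
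and on its support it lies between two positive constants.

Stop the two integrals in the mild formula for $w_t(x)$ at time $s\in[t-\delta,t]$. This gives an Itô process $Z_s$ with $Z_t=w_t(x)$. Its drift is $O(t-s)$, and its quadratic variation grows at a rate comparable to $t-s$. After a deterministic time change, $Z$ has bounded drift, and its diffusion coefficient is bounded above and below.

Choose an $\mathscr F_{t-\delta}$-measurable maximizer $z$ of $|\sigma'|$ within one period of $Z_{t-\delta}$. A Girsanov transformation with bounded integrand turns the difference between $Z$ and the straight path from $Z_{t-\delta}$ to $z$ into a martingale of bounded quadratic variation. This martingale is a time-changed Brownian motion, so it stays in any fixed neighborhood of $0$ with probability bounded below. The Girsanov density has bounded second moment. Hence, by the Cauchy–Schwarz inequality, $|\sigma'(w_t(x))|\ge\frac12\max|\sigma'|$ with conditional probability bounded below. ∎

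### A family of norms

Let $k$ be large, and set
$$\ell:=\log k,\qquad h:=\frac{\ell}{2\pi},\qquad J:=\lfloor\ell^{1/2}\rfloor,\qquad\mu:=\ell^{1/4},\qquad S:=\ell^4.$$
Constants $c,C>0$ depend only on the bounds for $a$ and $\beta$. A quantity is *negligible* if it is at most $C\mathrm e^{-c\mu}$. Multiplication by a power of $\ell$ preserves negligibility.

Divide $[0,\ell]$ into consecutive intervals $I_1,\dots,I_J$ of equal length. When $\log n\in I_j$, let $d_n$ be the distance from $\log n$ to the endpoints of $I_j$. Define the $j$th *band* and its *core* by
$$B_j:=\{n:\log n\in I_j,\ d_n\ge\mu\},\qquad B_j^\circ:=\{n:\log n\in I_j,\ d_n\ge2\mu\},$$
and let $B:=\bigcup_jB_j$. Note that
$$\sum_{n\in B_j}\frac1n\le C\ell^{1/2},\qquad\sum_{n\in B_j\setminus B_j^\circ}\frac1n\le C\mu,\qquad\sum_{n\le k,\ n\notin B}\frac1n\le C\ell^{3/4}.\tag{2.2}$$

For $\omega\in\{-1,1\}^J$, and also for $\omega=0$, define weights
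$$s_n:=\min(S,\mathrm e^{d_n/2})^{\omega_j}\quad(\log n\in I_j),\qquad s_n:=k/n\quad(n>k).$$
Then $s_n=S^{\omega_j}$ on $B_j$. On $[1,k]$, $\log s_n$ is a $\frac12$-Lipschitz function of $\log n$, and $s_k=1$. In particular, $ns_n\le k$ for all $n$.

Let $\phi_n(x):=\sqrt{2/\pi}\sin(nx)$. To a solution $v$ of (2.1) we associate
$$z_n(t):=n^{-1/2}\mathrm e^{-\mathrm int}\big[(\partial_tv_t,\phi_n)+\mathrm in(v_t,\phi_n)\big],\qquad X_t:=\big(\sqrt{s_n}\,z_n(t)\big)_{n\ge1}.$$
We view $X_t$ as an element of $\mathbb H:=\ell^2(\mathbf N;\mathbf C)$, with the *real* inner product $\langle u,u'\rangle=\operatorname{Re}\sum u_n\bar u'_n$. All operators, subspaces and dimensions are real. For fixed $k$, $\|X_t\|$ is equivalent to the $\mathscr H$-norm of $(v_t,\partial_tv_t)$.

For $y\in\mathbf T:=\mathbf R/2\pi\mathbf Z$, define sequences $\gamma(y)$, $\mathsf e(y)$ and $\mathsf f(y)$ by
$$\gamma_n(y):=\frac{\mathrm i\,\mathrm e^{-\mathrm iny}}{\sqrt{2\pi n}},\qquad\mathsf e_n:=s_n^{1/2}\gamma_n,\qquad\mathsf f_n:=s_n^{-1/2}\,\mathrm i\gamma_n.$$
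With $y_\pm:=t\pm x$, put
$$g(t,x):=\gamma(y_+)-\gamma(y_-),\qquad e(t,x):=\mathsf e(y_+)-\mathsf e(y_-),\qquad f(t,x):=\mathsf f(y_+)-\mathsf f(y_-).$$
Since $g_n(t,x)=n^{-1/2}\mathrm e^{-\mathrm int}\phi_n(x)$, equation (2.1) becomes
$$\mathrm dX_t=\int_0^\pi e(t,x)\,v_t(x)\,\big[\beta\,\mathrm dt\,\mathrm dx+a\cdot\xi(\mathrm dt\,\mathrm dx)\big],\qquad v_t(x)=\langle X_t,f(t,x)\rangle.\tag{2.3}$$

For $u\in\mathbb H$, Parseval's identity gives
$$\int_{\mathbf T}\langle u,\mathsf e\rangle^2\,\mathrm dy=\sum_n\frac{s_n|u_n|^2}{2n},\qquad\int_{\mathbf T}\langle u,\mathsf f\rangle^2\,\mathrm dy=\sum_n\frac{|u_n|^2}{2ns_n}.\tag{2.4}$$
The sequence $\mathsf f(y)$ is not in $\mathbb H$. However, (2.4) defines $\langle u,\mathsf f\rangle$, and $T\mathsf f$ for every Hilbert–Schmidt operator $T$, as square-integrable functions. We write $\|T\|_2$ for the Hilbert–Schmidt norm. A superscript, as in $\mathsf e^D$, restricts a sequence to the indices in $D$. We abbreviate $\gamma^j:=\gamma^{B_j}$ and $g^j:=g^{B_j}$.

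**Lemma 2.2.**

(i) *For every Hilbert–Schmidt operator $T$ and every $D\subset\mathbf N$,*
$$\int_{\mathbf T}\|T\mathsf e^D\|^2\le\|T\|_2^2\sup_{n\in D}\frac{s_n}{n},\qquad\int_{\mathbf T}\|T\mathsf f^D\|^2\le\|T\|_2^2\sup_{n\in D}\frac1{ns_n}.$$
*Both suprema are at most $S/m$ if $D\subset[m,\infty)$ and $m\le k$.*

(ii) *Let $D\subset[1,m]$ and $D'\subset[\mathrm e^\mu m,\infty)$, where $\mathrm e^\mu m\le k$. If $\mathsf a,\mathsf a'\in\{\mathsf e,\mathsf f\}$ and $\|T\|\le\ell^C$, then $\langle T\mathsf a^D,\mathsf a'^{D'}\rangle$ is negligible in $L^2(\mathbf T)$.*

(iii) *If $T_1,\dots,T_J$ are symmetric operators of norm at most $2$, then the functions*
$$\sum_j\langle T_j\gamma^j,\mathrm i\gamma^j\rangle\qquad\text{and}\qquad\sum_j\big[\langle T_j\mathrm i\gamma^j,\mathrm i\gamma^j\rangle-\langle T_j\gamma^j,\gamma^j\rangle\big]$$
*have $L^2(\mathbf T)$-norm at most $C\ell^{3/4}$.*

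*Parts (i) and (ii) also hold for $e,f$ as functions of $x\in[0,\pi]$ with $t$ fixed. Part (iii) also holds for $g$ as a function of $t$ with $x$ fixed.*

*Proof.* Sum (2.4) over the vectors $T^*u$, with $u$ in an orthonormal basis. This gives (i) with a factor $\frac12$ to spare. That factor covers the version for $e$ and $f$, because $y_+$ and $y_-$ together sweep $\mathbf T$ once as $x$ runs over $[0,\pi]$.

In (ii), the vector $T\mathsf a^D$ has norm at most $\ell^C$ and lies in a fixed subspace of dimension at most $2m$. Apply (i) to the projection onto that subspace.

For (iii), recall that a real quadratic form on a complex space is the sum of a Hermitian form and the real part of a complex quadratic form. The Hermitian part drops out of both expressions. Hence the $j$th summand contains only the frequencies $\pm(n+n')$ with $n,n'\in B_j$. The $J$ summands are therefore orthogonal, and each is bounded by $C\ell^{1/2}$. ∎

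Now take $k$ solutions of (2.3) that start from a frame. Let $\Gamma_t$ be their Gram matrix and $P_t$ the orthogonal projection onto their span. Define
$$H:=\|(1-P_t)e\|^2,\qquad F:=\|P_tf\|^2,\qquad G:=\langle P_te,P_tf\rangle.$$
These are functions of $(t,x)$ and of $\omega$. We have $\|e\|^2+\|f^{[1,k]}\|^2\le CS\ell$. Lemma 2.2(i), applied to the indices $n>k$, then gives $\int_0^\pi F\,\mathrm dx\le CS\ell$.

**Lemma 2.3.** *The solutions remain linearly independent, and*
$$\log\det\Gamma_t=\log\det\Gamma_0+M_t+\int_0^t\!\!\int_0^\pi\big[|a|^2(HF-G^2)+2\beta G\big]\,\mathrm dx\,\mathrm ds,\tag{2.5}$$
*where $M$ is a continuous martingale. The drift in (2.5) and $\mathrm d\langle M\rangle_t/\mathrm dt$ are bounded by $\ell^C$. Moreover, for $0\le t-s\le4\pi$,*
$$\mathrm E\big(\|P_t-P_s\|_2^2\mid\mathscr F_s\big)\le\ell^C(t-s).\tag{2.6}$$

*Proof.* Expand $\xi$ in an orthonormal basis $(\psi_m)_{m\ge1}$ of $L^2([0,\pi];\mathbf R^d)$. Then (2.3) reads $\mathrm dX=T_0X\,\mathrm dt+\sum_{m\ge1}T_mX\,\mathrm dW_m$, where
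$$T_0u=\int_0^\pi\beta\,\langle u,f\rangle\,e\,\mathrm dx,\qquad T_mu=\int_0^\pi(a\cdot\psi_m)\langle u,f\rangle\,e\,\mathrm dx.$$

For an operator $T$, put $T^\parallel:=PTP$ and $T^\perp:=(1-P)TP$. Applying $1+\epsilon T$ to the $k$ vectors changes $\log\det\Gamma$ by
$$2\epsilon\operatorname{tr}T^\parallel+\epsilon^2\big(\|T^\perp\|_2^2-\operatorname{tr}[(T^\parallel)^2]\big)+O(\epsilon^3).$$
The new span is the graph of $\epsilon T^\perp(1+\epsilon T^\parallel)^{-1}$ over the old one. So the first two Taylor coefficients of the new projection have Hilbert–Schmidt norms at most $2\|TP\|_2$ and $4\|TP\|_2^2$.

By Parseval's identity,
$$\sum_{m\ge1}\|T_m^\perp\|_2^2=\int|a|^2HF,\qquad\sum_{m\ge1}\operatorname{tr}[(T_m^\parallel)^2]=\sum_{m\ge1}(\operatorname{tr}T_m^\parallel)^2=\int|a|^2G^2.$$
These sums are at most $\sum_{m\ge1}\|T_mP\|_2^2=\int|a|^2\|e\|^2F\le\ell^C$. Also $\operatorname{tr}T_0^\parallel=\int\beta G$ and $\|T_0P\|_2\le\ell^C$.

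Itô's formula now gives (2.5) up to the first time of linear dependence. The right side of (2.5) cannot tend to $-\infty$ in finite time, so that time is infinite. Itô's formula for $P_t$ then gives (2.6). ∎

The same proof, with $s_n=1/n$, bounds the growth rate of $V_k$ above and below for each fixed $k\ge1$. So only large $k$ matter.

For every $\omega$, $\log\det\Gamma_t$ differs from $2(\log V_k(t)+\alpha kt)$ by an amount that is bounded in $t$. Cut time into windows of length $4\pi$. By (2.5) and the strong law for martingales, it suffices to estimate the conditional expectation of the drift over one window, given the past, with non-random errors.

The functions $e$ and $f$ are $2\pi$-periodic in $t$, so we label the window $[0,4\pi]$. For the rest of this section, $\mathrm E$ is conditional on the start of the window, and $\iint$ denotes integration over $[0,4\pi]\times[0,\pi]$. We put $\Delta_t:=P_t-P_0$.

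**Lemma 2.4.** *For every $\omega$, $\ \mathrm E\iint G^2\le C\ell^{3/2}$.*

*Proof.* Let shell $p$ be $\{n\le k:\mathrm e^p\le n<\mathrm e^{p+1}\}$ for $0\le p\le\lfloor\ell\rfloor$, and let shell $\lfloor\ell\rfloor+1$ be $\{n>k\}$. Let $\bar s_p$ be the largest weight in shell $p$. We claim that, for subsets $D,D'$ of shells $p,p'$,
$$\big\|\langle P_te^D,P_tf^{D'}\rangle\big\|_{L^2[0,\pi]}\le C\mathrm e^{-|p-p'|/4}.\tag{2.7}$$

Suppose that $p\le p'$. Then $\|P_te^D\|^2\le C\bar s_p$, and $P_te^D$ lies in a subspace of dimension at most $C\mathrm e^p$ that does not depend on $x$. For the last shell, use the range of $P_t$. By Lemma 2.2(i), the square of the left side of (2.7) is at most
$$C\mathrm e^{p-p'}\bar s_p/\bar s_{p'}\le C\mathrm e^{(p-p')/2}.$$
If $p>p'$, exchange the roles of $e$ and $f$. This proves (2.7).

The complement of $B$ meets at most $C\ell^{3/4}$ shells, and distinct bands are at least $\mu$ shells apart. By (2.7), $G$ differs from $\sum_j\langle P_tg^j,\mathrm ig^j\rangle$ by at most $C\ell^{3/4}$ in $L^2[0,\pi]$. By Lemma 2.2(i) and (2.6), replacing $P_t$ by $P_0$ in this sum causes an error that is negligible in mean square. Lemma 2.2(iii) finishes the proof. ∎

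Write $\operatorname{Av}$ for the average over $\omega\in\{-1,1\}^J$. Since $h^2/2=\ell^2/(8\pi^2)$, Theorem 1.1 is reduced to the two bounds
$$\mathrm E\iint|a|^2(HF-h^2)\le o(\ell^2)\qquad\text{for }\omega=0,\tag{2.8}$$
$$\operatorname{Av}\,\mathrm E\iint|a|^2(HF-h^2)\ge-o(\ell^2).\tag{2.9}$$

### The upper bound

*Proof of (2.8).* Let $\omega=0$, and put $H':=\|(1-P_t)g^B\|^2$ and $F':=\|P_t\,\mathrm ig^B\|^2$. Both are at most $C\ell$. By (2.2) and Lemma 2.2(i), $\|e^{B^c}\|^2$ and $\int_0^\pi\|P_tf^{B^c}\|^2\,\mathrm dx$ are at most $C\ell^{3/4}$. Therefore
$$\int_0^\pi|HF-H'F'|\,\mathrm dx\le C\ell^{15/8}.$$

Write $H'+F'=2h+\zeta$, so that
$$\zeta=\Big[\sum_{n\in B}\frac{1-\cos2nx}{\pi n}-2h\Big]+\big[\|P_t\,\mathrm ig^B\|^2-\|P_tg^B\|^2\big].$$
The first bracket is $O(\ell^{3/4})$ in $L^2[0,\pi]$. In the second, the terms that involve two different bands are negligible by Lemma 2.2(ii). In the remaining terms we replace $P_t$ by $P_0$ as before, and apply Lemma 2.2(iii). Thus $\mathrm E\iint\zeta^2\le C\ell^{3/2}$.

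Since $H'F'\le(h+\zeta/2)^2$, the left side of (2.8) is at most $C\ell^{15/8}$. ∎

### The lower bound

The lowest modes can change appreciably during a window, so we first remove them. Let $n_0:=\lfloor\mathrm e^{\mu/2}\rfloor$, and let $\mathbb L$ be the space of sequences supported in $[1,n_0]$. Let $P^+$ and $P^-$ be the projections onto $\operatorname{ran}P_0+\mathbb L$ and $\operatorname{ran}P_0\cap\mathbb L^\perp$. Each differs from $P_0$ by an operator of rank at most $2n_0$. Define
$$\theta(y):=(1-P^+)\mathsf e(y),\qquad\eta(y):=P^-\mathsf f(y),\qquad\bar H:=\|\theta\|^2,\qquad\bar F:=\|\eta\|^2.$$
These functions are known at the start of the window.

By (2.4),
$$\int_{\mathbf T}\bar F\ge\frac{k-2n_0}{2k}\ge c,\qquad\int_{\mathbf T}\bar H\ge\frac{2k-(k+2n_0)}{8k}\ge c.\tag{2.10}$$
The first bound uses $ns_n\le k$. The second keeps only the indices $k<n\le2k$.

The next proposition is the heart of the proof. It is a statement about an arbitrary $k$-plane and does not involve the noise.

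**Proposition 2.5.** *For every $r\in[\ell^{-3},\ell^3]$,*
$$\operatorname{Av}\int_{\mathbf T}\big(h-r\bar H-r^{-1}\bar F\big)_+\,\mathrm dy\le C\ell^{3/4}.$$

*Proof. Step 1: one band.* Let $\mathbb H_j$ be the space of sequences supported in $B_j$. Let $Z_j:\mathbf R^k\to\mathbb H_j$ have as its columns the amplitudes $(z_n(0))_{n\in B_j}$ of the $k$ solutions. It does not depend on $\omega$. The compression of $P_0$ to $\mathbb H_j$ is $S^{\omega_j}Z_j\Gamma_0^{-1}Z_j^*$.

Let $\Gamma^{(j)}$ be the Gram matrix at time $0$ that results from resetting to $1$ all weights with $\log n\in I_1\cup\dots\cup I_j$. Put
$$p_j:=Z_j(\Gamma^{(j)})^{-1}Z_j^*.$$
Then $0\le p_j\le1$, and $p_j$ *depends on $\omega$ only through $\omega_{j+1},\dots,\omega_J$.* For every $s>0$,
$$Z_j\big(\Gamma^{(j)}+(s-1)Z_j^*Z_j\big)^{-1}Z_j^*=p_j(1-p_j+sp_j)^{-1}.\tag{2.11}$$

If $\omega_j=1$, all weights with $\log n\in I_j$ are at least $1$, so
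$$\Gamma^{(j-1)}\ge\Gamma^{(j)}+(S-1)Z_j^*Z_j.$$
If $\omega_j=-1$, they are at most $1$, so
$$\Gamma^{(j-1)}\le\Gamma^{(j)}+(S^{-1}-1)Z_j^*Z_j.$$
Furthermore, the inverses of $\Gamma^{(j-1)}$ and $\Gamma_0$ differ by a matrix of rank at most $2\mathrm e^{(j-1)\ell/J}$.

Define
$$\varphi(p):=\frac{S(1-p)}{1-p+Sp},\qquad A_j:=\min\big(2,\,r\varphi(p_j)\big),\qquad A_j':=\min\big(2,\,r^{-1}\varphi(1-p_j)\big),$$
using the functional calculus. By (2.11) and the preceding remarks, there is a subspace $\mathbb K_j\subset\mathbb H_j$ of codimension at most $4n_0+2\mathrm e^{(j-1)\ell/J}$ such that, for $u\in\mathbb K_j$,
$$\begin{aligned}rS\,\|(1-P^+)u\|^2&\ge\langle A_ju,u\rangle&&\text{if }\omega_j=1,\\ r^{-1}S\,\|P^-u\|^2&\ge\langle A'_ju,u\rangle&&\text{if }\omega_j=-1.\end{aligned}\tag{2.12}$$
The codimension of $\mathbb K_j$ divided by $\min B_j$ is negligible. By Lemma 2.2(i), the components of $\gamma^j$ and $\mathrm i\gamma^j$ orthogonal to $\mathbb K_j$ are negligible in $L^2(\mathbf T)$.

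We also have
$$A_j+A_j'\ge2-4/\ell.\tag{2.13}$$
It suffices to check this for a scalar $p\in[0,1]$ at which both minima are below $2$. Then $\varphi(p)$ and $\varphi(1-p)$ are at most $2\ell^3$, and
$$\varphi(p)\varphi(1-p)=\Big(1-\frac{\varphi(p)}S\Big)\Big(1-\frac{\varphi(1-p)}S\Big)\ge\Big(1-\frac2\ell\Big)^2.$$
The arithmetic–geometric mean inequality gives (2.13).

*Step 2: adding the bands.* Fix $\omega$, and suppose that $\omega_j=1$. By (2.12), there is a contraction $W_j:\mathbb H\to\mathbb H_j$ such that
$$W_j\sqrt{rS}\,(1-P^+)u=A_j^{1/2}u\qquad(u\in\mathbb K_j).$$
Set $\tau_j:=W_j^*A_j^{1/2}\gamma^{B_j^\circ}$ and $\tau:=\sum_{\omega_j=1}\tau_j$. Then
$$r\bar H\ge2\sqrt r\,\langle\tau,(1-P^+)\mathsf e\rangle-\|\tau\|^2.$$

By Lemma 2.2(ii), $\langle\tau_j,\tau_{j'}\rangle$ is negligible for $j\ne j'$. So is the pairing of $\tau_j$ with $(1-P^+)\mathsf e^{B_j^c}$. Since $\mathsf e^{B_j}=\sqrt S\gamma^j$, the contribution of band $j$ is, up to an error that is negligible in $L^1(\mathbf T)$, at least
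$$2\langle A_j\gamma^{B_j^\circ},\gamma^j\rangle-\langle A_j\gamma^{B_j^\circ},\gamma^{B_j^\circ}\rangle=\langle A_j\gamma^j,\gamma^j\rangle-\langle A_j\gamma^{B_j\setminus B_j^\circ},\gamma^{B_j\setminus B_j^\circ}\rangle.$$
The last inner product is at most $C\mu$, by (2.2).

The same argument applies to $r^{-1}\bar F$ and the bands with $\omega_j=-1$, on which $\mathsf f^{B_j}=\sqrt S\,\mathrm i\gamma^j$. Hence, up to an error $O(\ell^{3/4})$ in $L^1(\mathbf T)$,
$$r\bar H+r^{-1}\bar F\ge\sum_{\omega_j=1}\langle A_j\gamma^j,\gamma^j\rangle+\sum_{\omega_j=-1}\langle A'_j\,\mathrm i\gamma^j,\mathrm i\gamma^j\rangle.\tag{2.14}$$

*Step 3: averaging the signs.* By Lemma 2.2(iii), we may replace $\mathrm i\gamma^j$ by $\gamma^j$ in (2.14) at a further cost of $O(\ell^{3/4})$. The right side becomes
$$\frac12\sum_j\langle(A_j+A_j')\gamma^j,\gamma^j\rangle+\frac12\sum_j\omega_j\langle(A_j-A_j')\gamma^j,\gamma^j\rangle.$$
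By (2.13) and (2.2), the first term is at least $h-C\ell^{3/4}$. In the second, the coefficient of $\omega_j$ depends only on $\omega_{j+1},\dots,\omega_J$ and is $O(\ell^{1/2})$. The summands are therefore orthogonal under $\operatorname{Av}$, and their sum has mean square at most $C\ell^{3/2}$. ∎

Next we compare $H$ and $F$ with $\bar H$ and $\bar F$ throughout the window. The map $(t,x)\mapsto(y_+,y_-)$ sends each half of the window onto $\mathbf T^2$. It is one-to-one off a null set, and $\mathrm dy_+\,\mathrm dy_-=2\,\mathrm dt\,\mathrm dx$.

**Lemma 2.6.** *For every $\omega$ there is a random field $R\ge0$, with $\mathrm E\iint R$ negligible, such that*
$$H\ge\bar H(y_+)+\bar H(y_-)-R,\qquad F\ge\bar F(y_+)+\bar F(y_-)-R,\tag{2.15}$$
$$HF\ge\bar H(y_+)\bar F(y_-)-R.\tag{2.16}$$

*Proof.* The operators $1-P^+$ and $P^-$ vanish on $\mathbb L$. So Lemma 2.2(i) gives
$$\int_{\mathbf T}\big(\|T\theta\|^2+\|T\eta\|^2\big)\le\frac{2S}{n_0}\|T\|_2^2\tag{2.17}$$
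for every Hilbert–Schmidt operator $T$. Also $\sup\bar H+\int\bar F\le\ell^C$. Taking $T$ of rank one, we see that $\langle\theta(y_+),\theta(y_-)\rangle$ and $\langle\eta(y_+),\eta(y_-)\rangle$ are negligible in $L^2(\mathbf T^2)$. The first is even negligible in $L^2(\mathrm dy_+)$ for each fixed $y_-$.

We use the inequality $\|u\|^2\ge2\langle\tau,u\rangle-\|\tau\|^2$ three times. With $\tau=\theta(y_+)-\theta(y_-)$, it gives
$$H\ge\|\tau\|^2-2\|\Delta_t\tau\|\,\|e\|.$$
With $\tau=\eta(y_+)-\eta(y_-)$, it gives
$$F\ge\|\tau\|^2-2\|\Delta_t\tau\|\,\|f^{[1,k]}\|-2\|\tau\|\,\|\Delta_tf^{(k,\infty)}\|.$$
Integrate the errors in $x$ for fixed $t$. They have negligible expectation by (2.17), Lemma 2.2(i) and (2.6). This proves (2.15).

The bound (2.16) needs more care, since $\bar F$ may be concentrated near a single point. The choice $\tau=\theta(y_+)$ gives
$$H\ge\bar H(y_+)-2|\langle\theta(y_+),\theta(y_-)\rangle|-\ell^C\|\Delta_t\theta(y_+)\|.\tag{2.18}$$
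Because $H\le\ell^C$, (2.15) shows that $HF\ge H\bar F(y_-)$ up to a negligible error. It remains to integrate the two errors in (2.18) against $\bar F(y_-)$. The first has already been dealt with.

For the second, take a time grid $(t_i)$ of mesh $n_0^{-1/4}$, and let $[t]$ be the last grid point not exceeding $t$. Then
$$\|\Delta_t\theta(y_+)\|\le\sum_i\|\Delta_{t_i}\theta(y_+)\|+\ell^C\|P_t-P_{[t]}\|_2.$$
The sum depends on $(t,x)$ only through $y_+$. By (2.17) and (2.6), its expected $L^1(\mathrm dy_+)$-norm is at most $\ell^Cn_0^{-1/4}$. The last term has expectation at most $\ell^Cn_0^{-1/8}$ at every point. Since $\int\bar F\le\ell^C$, both contributions are negligible. ∎

*Proof of (2.9).* Fix $\delta\in(0,\frac14)$. For each $\omega$, let
$$\mathscr B:=\big\{y\in\mathbf T:\ r\bar H(y)+r^{-1}\bar F(y)<(1-2\delta)h\ \text{ for some }r\in[\ell^{-3},\ell^3]\big\}.$$
Apply Proposition 2.5 and Markov's inequality along a geometric grid of values of $r$, with ratio at most $1+\delta$. This gives
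$$\operatorname{Av}|\mathscr B|\le C\delta^{-2}\ell^{-1/4}\log\ell.\tag{2.19}$$

Now fix $\omega$, and define
$$\mathscr I:=\int_{\mathbf T^2}\mathbf 1_{\{\operatorname{dist}(y,y')\ge2\delta\}}\,\bar H(y)\bar F(y')\,\mathrm dy\,\mathrm dy'.$$

*Case 1: $\mathscr I\ge\ell^{5/2}$.* Use (2.16) and Lemma 2.1 on $[2\pi,4\pi]\times[\delta,\pi-\delta]$. For large $k$,
$$\mathrm E\iint|a|^2HF\ge\tfrac12c_\delta\ell^{5/2}-1\ge\mathrm E\iint|a|^2h^2.$$

*Case 2: $\mathscr I<\ell^{5/2}$.* Consider the points whose $2\delta$-neighborhood carries more than half of $\int\bar F$. Any two of them are within distance $4\delta$, so they form a set of measure at most $8\delta$. By (2.10), the integral of $\bar H$ off this set is at most $C\mathscr I$. The same holds with $\bar H$ and $\bar F$ exchanged. Therefore
$$\mathscr B':=\mathscr B\cup\{\bar H>\ell^3\}\cup\{\bar F>\ell^3\}$$
has measure at most $|\mathscr B|+16\delta+C\ell^{-1/2}$.

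Suppose that $y_+,y_-\notin\mathscr B'$. Put $H_*:=\bar H(y_+)+\bar H(y_-)$, and define $F_*$ likewise. Then $H_*,F_*\le2\ell^3$, and
$$rH_*+r^{-1}F_*\ge2(1-2\delta)h\qquad(\ell^{-3}\le r\le\ell^3).$$
The first summand is at most $2$ at $r=\ell^{-3}$, and the second is at most $2$ at $r=\ell^3$. So for large $k$ they are equal at some intermediate $r$, and $H_*F_*\ge(1-2\delta)^2h^2$. By (2.15),
$$HF\ge(1-2\delta)^2h^2-4\ell^3R.$$
At all other points we use $HF\ge0$.

In both cases, for large $k$,
$$\mathrm E\iint|a|^2(HF-h^2)\ge-C\ell^2\big(\delta+\ell^{-1/2}+|\mathscr B|\big),$$
where $C$ does not depend on $\delta$. Average over $\omega$, use (2.19), let $k\to\infty$, and then let $\delta\downarrow0$. This proves (2.9), and with it Theorem 1.1. ∎

## 3. Proof of Theorem 1.2

It remains to identify the time average in (1.4). We show that a weakly damped solution becomes so rough that it is equidistributed modulo any period. We keep the normalization $L=\pi$. Constants may now also depend on $b$, $\sigma$, $\lambda$ and the function $\chi$ below.

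**Proposition 3.1.** *Assume (B), and let $\chi$ be continuous and periodic. There is a non-random function $\epsilon$, with $\epsilon(0)=0=\lim_{\alpha\downarrow0}\epsilon(\alpha)$, such that for every initial state,*
$$\limsup_{t\to\infty}\left|\frac1t\int_0^t\!\!\int_0^\pi\chi(w_s(x))\,\mathrm dx\,\mathrm ds-\pi\langle\chi\rangle\right|\le\epsilon(\alpha)\qquad\text{a.s.}$$

*Proof.* By Fejér's theorem we may take $\chi(z)=\mathrm e^{\mathrm iqz}$ with $q\ne0$. In this proof $\|\cdot\|$ is the $L^2$-norm, and
$$[\![Z]\!]:=\limsup_{t\to\infty}\frac1t\int_0^tZ_s\,\mathrm ds.$$

*Step 1: the traveling profile.* Extend $w_t$ and $b(w_t)$ to odd functions on $\mathbf T$, and let $\partial^{-1}$ denote the mean-zero antiderivative. Put
$$\psi_t(y):=\tfrac12\big(w_t+\partial^{-1}\partial_tw_t\big)(y-t).$$
Then $w_t(x)=\psi_t(t+x)-\psi_t(t-x)$.

Split the mild solution as $w=w^{(1)}+w^{(2)}$, where $w^{(1)}$ is the term that contains $b(w)$. Write $|y|$ for the distance from $y$ to $0$ in $\mathbf T$. Equation (1.2) gives
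$$\mathrm d\psi_t(y)=(\rho_t+\tilde\rho_t)(y)\,\mathrm dt+\frac\lambda2\int_0^\pi\Big(\frac x\pi-\mathbf 1_{\{|y-t|<x\}}\Big)\sigma(w_t(x))\cdot\xi(\mathrm dt\,\mathrm dx),\tag{3.1}$$
where
$$\rho_t(\cdot+t)=\partial^{-1}\big(\tfrac12b(w_t)-\alpha\,\partial_tw_t^{(1)}\big),\qquad\tilde\rho_t(\cdot+t)=-\alpha\,\partial^{-1}\partial_tw^{(2)}_t.$$

We claim that a.s.
$$[\![\,\|\partial_y\rho\|^2\,]\!]\le C,\qquad[\![\,\|\tilde\rho\|^2\,]\!]\le C\alpha.\tag{3.2}$$
Both bounds are clear if $\alpha=0$. Otherwise, the energy identity for $w^{(1)}$ gives
$$2\alpha\int_0^t\|\partial_sw^{(1)}\|^2\,\mathrm ds\le\int_0^t\|b(w)\|\,\|\partial_sw^{(1)}\|\,\mathrm ds,$$
and the first bound follows. Itô's formula for the squared $\mathscr H$-norm of $(w^{(2)},\partial_tw^{(2)})$ gives
$$4\alpha\int_0^t\|\partial_sw^{(2)}\|_{H^{-1}}^2\,\mathrm ds\le O(1)+Ct+M_t.$$
Here $M$ is a martingale whose quadratic variation is at most $C$ times the integral on the left. Since $M_t=o(\langle M\rangle_t)+O(1)$ a.s., the second bound follows.

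*Step 2: loss of low frequencies.* Let $U_t:=\mathrm e^{\mathrm iq\psi_t}$. For $r\in(0,1)$ define
$$\Phi_t^r:=\frac1{r^2}\int_0^r\mathrm du\int_{\mathbf T}\mathrm dy\ \cos\big(q[\psi_t(y+u)-\psi_t(y)]\big),$$
$$Q_t^r(z):=\frac1{r^2}\int_0^r\mathrm du\int_0^{r-u}\mathrm du'\ U_t(z+u)\,\overline{U_t(z-u')}.$$
For fixed $r$, the process $\Phi^r$ is bounded, and $|Q^r|\le\frac12$.

Let $D_t(z):=|\sigma(w_t(|z-t|))|^2$, which lies between two positive constants. By (3.1), the quadratic variation of $\psi_t(y+u)-\psi_t(y)$ grows at the rate $\frac{\lambda^2}4\int_y^{y+u}D_t$. The exception is a set of $y$ of measure $2u$, on which the rate is still $O(u)$. By Itô's formula and Fubini's theorem, the drift of $\Phi^r$ is
$$-\frac{q^2\lambda^2}8\int_{\mathbf T}D_t\operatorname{Re}Q_t^r-q\int_{\mathbf T}\partial_y\rho_t\,\operatorname{Im}Q_t^r+O\big(r+r^{-1}\|\tilde\rho_t\|\big).\tag{3.3}$$
The quadratic variation of $\Phi^r$ grows at a bounded rate.

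Fix an integer $N\ge2$. Split $U_t=U^{\rm lo}+U^{\rm mid}+U^{\rm hi}$ by cutting its Fourier series at the frequencies $1/(Nr)$ and $N/r$. A shift by at most $r$ changes $U^{\rm lo}$ by $O(1/N)$ in $L^2$. The integral of $U^{\rm hi}$ over a moving interval is $O(r/N)$ in $L^2$. Hence
$$\big\|Q_t^r-\tfrac12|U^{\rm lo}|^2\big\|_{L^1}\le C\big(N^{-1}+\|U^{\rm mid}\|\big).$$
Since $Q_t^r$ is bounded, $\|\operatorname{Im}Q_t^r\|^2$ obeys the same bound.

Now average over $r=N^{-2j}$, $1\le j\le N^2$. The middle frequency ranges are disjoint, so the average of $\|U^{\rm mid}\|$ is at most $C/N$. Every low range contains $[-N,N]$. Let $U_t^{\le N}$ be the part of $U_t$ with frequencies in that interval. By (3.3), the average of the processes $\Phi^r$ has drift at most
$$-c\|U_t^{\le N}\|^2+CN^{-1/2}\big(1+\|\partial_y\rho_t\|\big)+C_N\|\tilde\rho_t\|.$$
That average is bounded, and its martingale part is $o(t)$ a.s. So (3.2) implies
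$$[\![\,\|U^{\le N}\|^2\,]\!]\le CN^{-1/2}+C_N\sqrt\alpha\qquad\text{a.s.}\tag{3.4}$$

*Step 3: back to $w$.* Fix $\delta\in(0,1)$, and consider
$$\frac1\delta\int_t^{t+\delta}\!\!\int_0^\pi\mathrm e^{\mathrm iqw_s(x)}\,\mathrm dx\,\mathrm ds=\frac1\delta\int_t^{t+\delta}\!\!\int_0^\pi U_s(s+x)\,\overline{U_s(s-x)}\,\mathrm dx\,\mathrm ds.\tag{3.5}$$
Replacing $U_s$ by $U_t$ causes an error of at most $C\delta^{-1}\int_t^{t+\delta}\|\psi_s-\psi_t\|\,\mathrm ds$.

The upper time average of this error is a.s. at most $C\sqrt\delta$. For the drift in (3.1), this follows from (3.2). For the martingale part, the error integrated over $t\in[m,m+1]$ is $\mathscr F_{m+2}$-measurable and has bounded second moment. Its conditional mean given $\mathscr F_m$ is at most $C\sqrt\delta$. So the strong law for martingales applies along even and odd $m$.

After the replacement, Fourier expansion bounds the modulus of (3.5) by
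$$C\sum_{n,m\in\mathbf Z}\frac{|\hat U_t(n)|\,|\hat U_t(m)|}{(1+\delta|n-m|)(1+|n+m|)}.$$
The kernel is square summable and $\|U_t\|^2=2\pi$. So this sum is at most $C_\delta\|U_t^{\le N}\|$, plus a non-random term that tends to $0$ as $N\to\infty$ for fixed $\delta$.

Average over $t$ and use (3.4). Then let $\alpha\to0$, $N\to\infty$ and $\delta\to0$, in this order. ∎

*Proof of Theorem 1.2.* Under (B), part 1 follows from Theorem 1.1 and Proposition 3.1 with $\chi=|\sigma'|^2$. If $|\sigma'|$ is a positive constant, Theorem 1.1 suffices.

For part 2, fix $\delta\in(0,K)$. There is $k_0$ such that, for all small $\alpha$ and all $k\ge k_0$,
$$(K-\delta)(\log k)^2-\alpha k\le\Lambda_k\le(K+\delta)(\log k)^2-\alpha k.$$
For $k<k_0$, $\Lambda_k$ is bounded uniformly in $\alpha$, by the remark after Lemma 2.3. For any $K'>0$, the function $K'(\log k)^2-\alpha k$ has supremum over $k\ge k_0$ asymptotic to $K'\log^2(1/\alpha)$. Its last zero is asymptotic to $K'\alpha^{-1}\log^2(1/\alpha)$. Letting $\delta\downarrow0$ proves part 2.

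For part 3, let $\varsigma_1(t)\ge\dots\ge\varsigma_k(t)$ be the singular values of the solution map on the span of a $k$-frame. The product $\varsigma_1\cdots\varsigma_j$ is the norm of the $j$th exterior power of that map. Up to factors bounded in $t$, it equals the largest volume $V_j(t)$ among the subframes of size $j$. Consequently, for $j<m\le k$,
$$(m-j)\liminf_{t\to\infty}\frac{\log\varsigma_j(t)}t\ge\underline\Lambda_m-\overline\Lambda_j\qquad\text{a.s.}$$

If $\alpha>0$, take $j=\lceil\alpha^{-1+\delta}\rceil$ and $m=\lfloor1/\alpha\rfloor$. By part 1, the right side is
$$\big(1-(1-\delta)^2+o(1)\big)K\log^2(1/\alpha),$$
which is positive for small $\alpha$. If $\alpha=0$, then $\underline\Lambda_m\to\infty$, so the right side is positive for every fixed $j$ once $m$ is large. ∎
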